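\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{mathpazo}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\tow}{tow}
\newcommand{\e}{\varepsilon}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\WFA}{\textsf{\textup{WFA}}_{1/2}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{remark}[theorem]{Remark}

\title{\textbf{Competitive Ratio of Metrical Service Systems with Multiple Servers}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a metrical service system with multiple servers, an online algorithm controls $k$ servers in a metric space. Each request is a set of at most $\ell$ points, and some server has to move to one of them. For $\ell=1$ this is the $k$-server problem, and for $k=1$ it is the problem of chasing small sets. Both cases admit a competitive ratio that does not depend on the metric space. Chiplunkar and Vishwanathan~\cite{CV15} asked whether the same holds for all $k$ and $\ell$.

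We answer this question affirmatively and determine how the optimal deterministic ratio grows. For every $k$ and every $\ell\geq 3$, it is a tower of $k$ twos with $\Theta(\ell)$ on top. Even for requests of two points, it is a tower of height $k\pm O(1)$. The upper bound holds for the generalized work function algorithm. It follows from a criterion for the competitiveness of this algorithm that applies to arbitrary metrical task systems.
\end{abstract}

\section{Introduction}

Server problems are among the basic models of online computation. In the \emph{$k$-server problem}~\cite{MMS90}, points of a metric space are requested one at a time. Each request must be visited by one of $k$ servers before the next is revealed, and the cost is the total distance travelled. A deterministic algorithm is \emph{$c$-competitive} if, on every request sequence, its cost is at most $c$ times the offline optimum plus a constant that does not depend on the sequence. It is \emph{strictly} $c$-competitive if this constant is zero. Fiat, Rabani and Ravid~\cite{FRR94} were the first to obtain a ratio depending only on $k$. Koutsoupias and Papadimitriou~\cite{KP95} reduced it to $2k-1$, and Coester, Koutsoupias and Zbysi\'nski~\cite{CKZ26} recently obtained the optimal ratio $k$.

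A second classical problem has a single server, but lets the algorithm choose where to go. A request is a set of at most $\ell$ points, and the server must visit one of them. This is known as a \emph{metrical service system} of width $\ell$, and it is equivalent to traversing layered graphs of width $\ell$. Its optimal deterministic ratio is $2^{\Theta(\ell)}$~\cite{FFK98,Bur96}.

The common generalization is the \emph{metrical service system with multiple servers}, or $(k,\ell)$-MSSMS. There are $k$ servers, a request is a nonempty set of at most $\ell$ points, and it is served by having some server on one of these points. Thus the algorithm chooses both the server and the destination. Let $c(k,\ell)$ be the infimum of all $c$ such that every metric space admits a deterministic $c$-competitive algorithm for this problem.

Feuerstein~\cite{Feu98} introduced the problem for uniform metrics. There, the optimal ratio lies between $\binom{k+\ell}{\ell}-1$ and $k$ times this number~\cite{Feu98,CV15}. For general metrics, Chiplunkar and Vishwanathan~\cite{CV15} proved
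\[
c(k,\ell)\geq\binom{k+2\ell-1}{k}-\binom{k+\ell-1}{k},
\]
and asked whether $c(k,\ell)$ is finite. We know of no published upper bound on $c(k,\ell)$ for any pair $k,\ell\geq 2$.

The closest related work concerns the \emph{generalized $k$-server problem}~\cite{KT04}, in which each server has its own metric space and a request offers one point to each server. For two servers, Sitters and Stougie~\cite{SS06} gave a competitive algorithm, and Sitters~\cite{Sit14} showed that the generalized work function algorithm is competitive. Bansal, Eli\'a\v{s} and Koumoutsos~\cite{BEK17} proved a lower bound that is doubly exponential in $k$.

\paragraph*{Our Results.}
We show that $c(k,\ell)$ is always finite. The algorithm is the generalized work function algorithm with parameter $1/2$, which we denote by $\WFA$ and recall in Section~\ref{sec:prelim}. Write $\tow_0(x)=x$ and $\tow_{k}(x)=2^{\tow_{k-1}(x)}$.

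\begin{theorem}\label{thm:main}
For all $k,\ell\geq 1$ and every metric space, $\WFA$ is strictly $\tow_k(840\ell)$-competitive for $(k,\ell)$-MSSMS.
\end{theorem}

This bound is far larger than the ratios for $k=1$, for $\ell=1$, or for uniform metrics. Our second result shows that such growth cannot be avoided.

\begin{theorem}\label{thm:lower}
Let $k\geq 1$, $\ell\geq 3$ and $c<\tow_k(\ell-2)$. Then there is a finite ultrametric space on which no deterministic algorithm is $c$-competitive for $(k,\ell)$-MSSMS. The same holds for $k\geq 3$, $\ell=2$ and $c<\tow_{k-2}(1)$.
\end{theorem}

Together, the theorems give $c(k,\ell)=\tow_k(\Theta(\ell))$ for all $k\geq1$ and $\ell\geq 3$, with absolute constants. For example, the ratio for two servers is doubly exponential in $\ell$.

\begin{remark}
While $c(k,1)=k$, for $k\geq3$ we get $\tow_{k-2}(1)\leq c(k,2)\leq \tow_{k+4}(1)$. So offering a single alternative to each requested point changes the ratio from linear to a tower.
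\end{remark}

\paragraph*{A task system perspective on the result.}
In a \emph{metrical task system}~\cite{BLS92}, the algorithm occupies a state in a metric space $Z$. On seeing a task $\tau:Z\to[0,\infty]$, it moves to a state $y$ and pays the distance moved plus $\tau(y)$. Let $\opt_s(\sigma)$ be the offline cost of a task sequence $\sigma$ when starting from the state $s$.

Fix a family $\calT$ of tasks and a number $B\geq 1$. A \emph{$B$-ladder of length $n$} consists of states $s_1,\dots,s_n$, finite sequences $\sigma_1,\dots,\sigma_n$ of tasks from $\calT$, and scales $r_1\geq\dots\geq r_n>0$ such that, for every $j$,
\begin{equation}\label{eq:ladder}
\opt_{s_j}(\sigma_j)\geq Br_j
\qquad\text{and}\qquad
\opt_{s_h}(\sigma_j)\leq r_j\quad\text{for all }h<j.
\end{equation}
That is, $\sigma_j$ is expensive from $s_j$ and cheap from all earlier states. The absence of long ladders is enough for competitiveness, however many states there are.

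\begin{theorem}\label{thm:ladder}
Let $\calT$ be a family of tasks on a finite metric space that has no $B$-ladder of length $N$. Then $\WFA$ is strictly $3(24B)^N$-competitive on sequences of tasks from $\calT$.
\end{theorem}

\paragraph*{Requests with penalties and joint service.}
Our induction needs a larger class of requests, and it proves the upper bound for all of them. Let $X=X_1\times\dots\times X_k$ be a product of metric spaces, with $d(x,y)=\sum_i d_i(x_i,y_i)$. A task $\tau$ on $X$ is \emph{$\ell$-local} if there are sets $R_i\subseteq X_i$ of at most $\ell$ \emph{marked points} each such that
\begin{equation}\label{eq:local}
\tau(y)\leq\tau(x)\quad\text{whenever $y_i=x_i$ for every $i$ with $x_i\in R_i$.}
\end{equation}
In words, moving servers that are not on marked points never increases the cost of the task.

\begin{theorem}\label{thm:local}
On every product of $k$ metric spaces, $\WFA$ is strictly $\tow_k(840\ell)$-competitive on sequences of $\ell$-local tasks.
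\end{theorem}

Such tasks may allow a request to be rejected at a penalty, offer different points to different servers, or require several servers at once. For instance, in a single metric space a request may name $\ell$ points and charge an arbitrary nonincreasing function of the set of those that are occupied.

\paragraph*{Proof idea of the main result.}
As usual for work function algorithms~\cite{CL92,KP95,Sit14}, we bound a quantity called the extended cost by the increase of a potential. Like Sitters~\cite{Sit14}, we take the potential to be a minimum, over tuples of states, of an expression with slack terms. Our slack terms are defined through all possible futures. The slack of a state measures how much a future task sequence can raise the work function there, after we deduct a large multiple of what that sequence costs from the earlier states of the tuple. The $j$th slack has weight $\e^j$. An exchange argument shows that a shortest optimal tuple is a ladder. If ladders are short, there is therefore room to append the current state of the algorithm, and this pays for the extended cost. This proves Theorem~\ref{thm:ladder}.

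We then bound ladders for $k$ servers by induction on $k$. An argument modelled on the sunflower lemma~\cite{ER60} finds, in any long ladder, a state $s_j$ and many earlier states with the following property. They all nearly agree on the servers in some proper subset $I$, and the earlier states are pairwise far apart in every other coordinate. Each earlier state serves $\sigma_j$ cheaply, and at any one time only a few of these solutions can use a server outside $I$. So the servers in $I$ have many cheap solutions that skip some tasks, with each task skipped by few of them. The induction hypothesis, applied to tasks with penalties, merges these into one cheap solution that skips nothing. This solution is available from $s_j$, which contradicts~\eqref{eq:ladder}.

For the lower bound, we show that one extra server allows requests of size $u+1$ to simulate requests of size $2^u$. The recursion on two copies of a space follows Fiat et al.~\cite{FFK98}. The use of servers that move at very different scales comes from lower bounds for weighted servers~\cite{FR94,BEK17}.

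\paragraph*{Discussion.}
Our lower bound uses an adaptive adversary, so the randomized ratio against an oblivious adversary may be much smaller. It also uses ultrametrics with many scales, and we do not determine the ratio on particular spaces such as the line. We make no claim about running time. Finally, Theorem~\ref{thm:ladder} gives only a sufficient condition, and we do not characterize the task systems on which $\WFA$ is competitive.

\section{Preliminaries and Notations}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and logarithms are to base two. For a point $x$ of a product space and a set $I$ of coordinates, $x_I$ is the projection of $x$ to these coordinates. A product of zero spaces is a single point.

\paragraph*{Tasks and paths.}
A \emph{task} on a metric space $(Z,d)$ is a function $\tau:Z\to[0,\infty]$ that is finite somewhere. A \emph{path} from $s$ for a sequence $\sigma=(\tau_1,\dots,\tau_T)$ is a sequence of states $y_0=s,y_1,\dots,y_T$. Its cost is
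\[
\cost(y)=\sum_{t=1}^T\bigl(d(y_{t-1},y_t)+\tau_t(y_t)\bigr),
\]
and $\opt_s(\sigma)$ is the infimum of these costs. It is always finite. We write $\tau\sigma$ for the sequence $\sigma$ preceded by the task $\tau$.

\paragraph*{Work functions.}
Assume for now that $Z$ is finite. For $w:Z\to\mathbb{R}$ and a task $\tau$, define
\[
(w\tau)(x)=\min_{y}\{w(y)+\tau(y)+d(y,x)\},
\qquad
\widehat w(x)=\min_y\{w(y)+\tfrac12 d(y,x)\}.
\]
The function $w\sigma$ is obtained by applying the tasks of $\sigma$ in order. Given an initial state $a_0$ and tasks $\tau_1,\tau_2,\dots$, the \emph{work functions} are $w_0=d(a_0,\cdot)$ and $w_t=w_{t-1}\tau_t$. They are nonnegative and $1$-Lipschitz. The value $w_t(x)$ is the least cost of serving $\tau_1,\dots,\tau_t$ from $a_0$ and then moving to $x$. In particular, $\min w_t=\opt_{a_0}(\tau_1,\dots,\tau_t)$.

\begin{proposition}\label{prop:basic}
The following hold for all states $s,x,y$, tasks $\tau$ and finite sequences $\sigma$.
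\begin{enumerate}
\item $\opt_y(\sigma)\leq d(y,s)+\opt_s(\sigma)$ and $\opt_y(\tau\sigma)\leq\tau(y)+d(y,s)+\opt_s(\sigma)$.
\item The function $\widehat w$ is $\frac12$-Lipschitz and is at most $w$. Moreover,
\[
\widehat{w\tau}(x)=\min_z\{w(z)+\tau(z)+\tfrac12d(z,x)\}.
\]
\item If $w$ is $1$-Lipschitz, then $\widehat{w\sigma}(x)\leq w(s)+\frac32\opt_s(\sigma)+\frac12d(s,x)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first two parts follow from the triangle inequality. For the third, let an optimal path for $\sigma$ from $s$ end at $z$. Then $(w\sigma)(z)\leq w(s)+\opt_s(\sigma)$ and $d(z,x)\leq\opt_s(\sigma)+d(s,x)$.
\end{proof}

\paragraph*{The generalized work function algorithm.}
On receiving $\tau_t$, the algorithm $\WFA$~\cite{Bur96,Sit14} moves from $a_{t-1}$ to a state $a_t$ that minimizes
\begin{equation}\label{eq:rule}
w_{t-1}(y)+\tau_t(y)+\tfrac12d(a_{t-1},y)
\end{equation}
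over all states $y$. Ties are broken arbitrarily, and any resulting path $a_0,a_1,\dots$ is called a \emph{run}. By Proposition~\ref{prop:basic}, the minimum value of~\eqref{eq:rule} is $\widehat{w_t}(a_{t-1})$. The \emph{extended cost} of step $t$ is
\[
\nabla_t=\widehat{w_t}(a_{t-1})-w_{t-1}(a_{t-1}).
\]
The next lemma is a form of the standard extended cost argument~\cite{CL92,Sit14}.

\begin{lemma}\label{lem:extended}
Every run satisfies $\widehat{w_t}(a_t)=w_t(a_t)$ for $t\geq0$ and $0\leq\tau_t(a_t)\leq\nabla_t$ for $t\geq1$. Its cost is at most $3\sum_t\nabla_t$.
\end{lemma}
\begin{proof}
We have $\widehat{w_0}(a_0)=w_0(a_0)=0$. For $t\geq1$, put $\delta_t=d(a_{t-1},a_t)$. Then
\[
w_t(a_t)\leq w_{t-1}(a_t)+\tau_t(a_t)=\widehat{w_t}(a_{t-1})-\tfrac12\delta_t\leq\widehat{w_t}(a_t)\leq w_t(a_t),
\]
so equality holds throughout. This proves the first assertion. It also gives
\[
\tfrac12\delta_t=\nabla_t-w_t(a_t)+w_{t-1}(a_{t-1}),
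\]
and summing over $t$ yields $\sum_t\delta_t\leq2\sum_t\nabla_t$. Finally,
\[
\tau_t(a_t)=\widehat{w_t}(a_{t-1})-\bigl(w_{t-1}(a_t)+\tfrac12\delta_t\bigr)
\leq\widehat{w_t}(a_{t-1})-\widehat{w_{t-1}}(a_{t-1})=\nabla_t.\qedhere
\]
\end{proof}

\paragraph*{Infinite spaces.}
On an infinite space, work functions are defined with infima. For local tasks, the usual passage to lazy servers~\cite{MMS90} reduces everything to the finite case.

\begin{observation}\label{obs:finite}
Let $\sigma$ be a finite sequence of $\ell$-local tasks on a product $X$ of $k$ metric spaces. Then the minimum of~\eqref{eq:rule} is always attained. Every run on $\sigma$ is also a run in a product $Z\subseteq X$ of $k$ finite spaces, and $\opt_{a_0}(\sigma)$ is the same in $Z$ and in $X$.
\end{observation}
\begin{proof}
Let $P_i$ consist of the initial position of server $i$ and all points of $X_i$ marked by tasks of $\sigma$, and let $P=P_1\times\dots\times P_k$. Given a path $y_0=a_0,y_1,\dots,y_t$, define a path $y'$ in $P$ as follows. At each step, server $i$ moves to its position in $y$ if that position is marked by the current task, and otherwise stays where it is. By~\eqref{eq:local}, no task becomes more expensive. The triangle inequality for each server then gives
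\[
\cost(y')+d(y'_t,y_t)\leq\cost(y).
\]
Hence paths in $P$ suffice to compute $w_t(x)$ for every $x$, and to compute the optimum. Minimizing~\eqref{eq:rule} amounts to minimizing $\cost(y)+\frac12d(a_{t-1},y_t)$ over paths, so these finitely many paths suffice for that too. Now take for $Z$ any finite product that contains $P$ and all states of the run.
\end{proof}

\section{Proof of our competitive bounds}

We begin with two lemmas about a potential function, from which Theorem~\ref{thm:ladder} follows. We then apply it to local tasks, and end with the lower bound.

Let $Z$ be finite, and let $\calT$ be a family of tasks on $Z$ with no $B$-ladder of length $N$. Put
\[
A=6B,\qquad \e=\frac1{4A}=\frac1{24B}.
\]
For a $1$-Lipschitz function $w$, an integer $j\geq1$ and states $s_0,\dots,s_{j-1},x$, define the \emph{slack}
\begin{equation}\label{eq:slack}
g_w(s_0,\dots,s_{j-1};x)=\sup_{\sigma}\Bigl\{\widehat{w\sigma}(x)-w(x)-A\sum_{h=0}^{j-1}(j-h)\opt_{s_h}(\sigma)\Bigr\},
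\end{equation}
where $\sigma$ ranges over all finite sequences of tasks from $\calT$, including the empty one. The supremum is finite, by part~3 of Proposition~\ref{prop:basic} with $s=s_0$. Let
\[
F_w(s_0,\dots,s_n)=w(s_0)-\sum_{j=1}^n\e^j\,g_w(s_0,\dots,s_{j-1};s_j).
\]
The \emph{potential} $\Phi(w)$ is the minimum of $F_w(s_0,\dots,s_n)$ over all $0\leq n\leq N$ and all states $s_0,\dots,s_n$.

\begin{lemma}\label{lem:short}
The minimum defining $\Phi(w)$ is attained by a tuple with $n\leq N-1$.
\end{lemma}
\begin{proof}
Take a minimizer $(s_0,\dots,s_n)$ with $n$ as small as possible. We show that $s_1,\dots,s_n$ are the states of a $B$-ladder, which forces $n<N$. For $i\in[n]$, write
\[
\rho_i=g_w(s_0,\dots,s_{i-1};s_i),\qquad V_i=\sum_{j=i}^n\e^{j-i}\rho_j.
\]

\begin{claim}\label{clm:exchange}
For every $i\in[n]$, we have $\rho_i>0$, and $g_w(s_0,\dots,s_{i-1};x)\leq2\rho_i$ for all $x\in Z$.
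\end{claim}
\begin{proof}
The shorter tuple $(s_0,\dots,s_{i-1})$ is not a minimizer, so $V_i>0$. Comparison with the tuple $(s_0,\dots,s_{i-1},x)$ gives $g_w(s_0,\dots,s_{i-1};x)\leq V_i$. For $j\geq i$, the sum deducted in~\eqref{eq:slack} can only decrease when $j$ is replaced by $i$. Therefore $\rho_j\leq g_w(s_0,\dots,s_{i-1};s_j)\leq V_i$, and
\[
V_i\leq\rho_i+\frac{\e}{1-\e}V_i\leq\rho_i+\tfrac12V_i.
\]
Thus $0<V_i\leq2\rho_i$.
\end{proof}

For each $j\in[n]$, choose a sequence $\sigma_j$ such that
\begin{equation}\label{eq:witness}
\widehat{w\sigma_j}(s_j)-w(s_j)\geq\tfrac12\rho_j+A\sum_{h=0}^{j-1}(j-h)\opt_{s_h}(\sigma_j),
\end{equation}
and put
\[
m_j=\tfrac12\rho_j+A\sum_{h=0}^{j-1}\opt_{s_h}(\sigma_j)>0.
\]
By Proposition~\ref{prop:basic}, the left side of~\eqref{eq:witness} is at most $\frac32\opt_{s_j}(\sigma_j)$. Hence
\begin{equation}\label{eq:preladder}
\opt_{s_j}(\sigma_j)\geq\tfrac23m_j
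\qquad\text{and}\qquad
\opt_{s_h}(\sigma_j)\leq m_j/A\quad\text{for all }h<j.
\end{equation}

It remains to make the scales monotone. Let $1\leq i<j$, and use $\sigma_j$ in the supremum defining $g_w(s_0,\dots,s_{i-1};s_j)$. For every $h<j$, the coefficient with which $\opt_{s_h}(\sigma_j)$ is deducted there is smaller, by at least $A$, than its coefficient in~\eqref{eq:witness}. With Claim~\ref{clm:exchange}, this gives
\[
m_j\leq g_w(s_0,\dots,s_{i-1};s_j)\leq2\rho_i\leq4m_i.
\]
Define $r_j=\frac4A\min\{m_1,\dots,m_j\}$. These numbers are positive and nonincreasing, and $m_j/A\leq r_j\leq4m_j/A$. By~\eqref{eq:preladder}, we have $\opt_{s_h}(\sigma_j)\leq r_j$ for $h<j$ and $\opt_{s_j}(\sigma_j)\geq\frac A6r_j=Br_j$. This is~\eqref{eq:ladder}.
\end{proof}

The next lemma uses the free position in the tuple to pay for the extended cost.

\begin{lemma}\label{lem:step}
Let $w$ be $1$-Lipschitz, let $\tau\in\calT$, and let $a$ be a state with $\nabla:=\widehat{w\tau}(a)-w(a)\geq0$. Then
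\[
\Phi(w\tau)-\Phi(w)\geq\e^N\nabla.
\]
\end{lemma}
\begin{proof}
Write $w'=w\tau$. By Lemma~\ref{lem:short}, $\Phi(w')=F_{w'}(s_0,\dots,s_n)$ for a tuple with $n\leq N-1$. For each $j$, choose a state $y_j$ such that
\[
w'(s_j)=w(y_j)+\kappa_j,\qquad\text{where }\kappa_j=\tau(y_j)+d(y_j,s_j).
\]
For every sequence $\sigma$, Proposition~\ref{prop:basic} gives
\[
\widehat{w\tau\sigma}(y_j)\geq\widehat{w'\sigma}(s_j)-\tfrac12\kappa_j
\qquad\text{and}\qquad
\opt_{y_h}(\tau\sigma)\leq\kappa_h+\opt_{s_h}(\sigma).
\]
Using the sequences $\tau\sigma$ in~\eqref{eq:slack}, we obtain for every $j\in[n]$
\[
g_w(y_0,\dots,y_{j-1};y_j)\geq g_{w'}(s_0,\dots,s_{j-1};s_j)+\tfrac12\kappa_j-A\sum_{h=0}^{j-1}(j-h)\kappa_h.
\]
Using the sequence that consists of $\tau$ alone, we obtain
\[
g_w(y_0,\dots,y_n;a)\geq\nabla-A\sum_{h=0}^{n}(n+1-h)\kappa_h.
\]
The tuple $(y_0,\dots,y_n,a)$ is allowed in the definition of $\Phi(w)$. Substituting these bounds and $w(y_0)=w'(s_0)-\kappa_0$, and collecting the coefficient of each $\kappa_h\geq0$, we get
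\[
\Phi(w)\leq\Phi(w')-\e^{n+1}\nabla-\sum_{h=0}^n\e^h\kappa_h\Bigl(\frac12-A\sum_{m\geq1}m\e^m\Bigr).
\]
Since $A\sum_{m\geq1}m\e^m=A\e/(1-\e)^2\leq\frac12$ and $n+1\leq N$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ladder}}

Consider a run from $a_0$ on a sequence $\sigma=(\tau_1,\dots,\tau_T)$ of tasks from $\calT$. Tuples with $n=0$ show that $\Phi(w_T)\leq\min w_T=\opt_{a_0}(\sigma)$.

We next check that $\Phi(w_0)\geq0$. For all states $s_0,x$ and every sequence $\sigma'$, Proposition~\ref{prop:basic} gives
\[
\widehat{w_0\sigma'}(x)-w_0(x)\leq\tfrac32\opt_{a_0}(\sigma')\leq\tfrac32w_0(s_0)+\tfrac32\opt_{s_0}(\sigma').
\]
As $A\geq\frac32$, every slack in $F_{w_0}(s_0,\dots,s_n)$ is at most $\frac32w_0(s_0)$. So
\[
F_{w_0}(s_0,\dots,s_n)\geq w_0(s_0)\Bigl(1-\frac32\cdot\frac{\e}{1-\e}\Bigr)\geq0.
\]

Now apply Lemma~\ref{lem:step} with $w=w_{t-1}$, $\tau=\tau_t$ and $a=a_{t-1}$, and sum over $t$. This gives
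\begin{equation}\label{eq:total}
\sum_{t=1}^T\nabla_t\leq(24B)^N\opt_{a_0}(\sigma).
\end{equation}
Theorem~\ref{thm:ladder} follows from~\eqref{eq:total} and Lemma~\ref{lem:extended}.

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:local}}

Fix $\ell$. Call a positive integer $\Gamma$ a \emph{bound for $k$ servers} if
\[
\sum_t\nabla_t\leq\Gamma\opt_{a_0}(\sigma)
\]
for every run on every sequence $\sigma$ of $\ell$-local tasks, in every product of at most $k$ finite metric spaces. On a single point we have $\nabla_t=\tau_t(a_0)$, so $1$ is a bound for zero servers.

We first show that such a bound lets us merge solutions that skip tasks. The cost of a path \emph{with the times in $E$ skipped} is its cost after the terms $\tau_t(y_t)$ with $t\in E$ are deleted. All movement is still counted.

\begin{lemma}\label{lem:merge}
Let $\Gamma$ be a bound for $k$ servers. Let $\sigma=(\tau_1,\dots,\tau_T)$ be a sequence of $\ell$-local tasks on a product of at most $k$ finite spaces. Suppose that there are $H\geq1$ paths from a state $s$ and sets $E_1,\dots,E_H\subseteq[T]$ such that the following hold.
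\begin{enumerate}
\item For every $h$, the $h$th path has cost at most $K$ with the times in $E_h$ skipped.
\item Every $t\in[T]$ lies in at most $H/(2\Gamma)$ of the sets $E_h$.
\end{enumerate}
Then $\opt_s(\sigma)\leq6\Gamma K$.
\end{lemma}
\begin{proof}
We construct numbers $p_t\geq0$, the truncated tasks $\tau'_t=\min\{\tau_t,p_t\}$, and a run $a_0=s,a_1,\dots,a_T$ on $\sigma'=(\tau'_1,\dots,\tau'_T)$. Truncation preserves~\eqref{eq:local}, so the tasks $\tau'_t$ are $\ell$-local.

Suppose that this has been done up to time $t-1$, and let $w_{t-1}$ be the work function of $\tau'_1,\dots,\tau'_{t-1}$. Let $a_t$ minimize~\eqref{eq:rule} with the original task $\tau_t$, and define $p_t$ so that the minimum value is $w_{t-1}(a_{t-1})+p_t$. By Lemma~\ref{lem:extended},
\[
w_{t-1}(y)+\tfrac12d(a_{t-1},y)\geq w_{t-1}(a_{t-1})\quad\text{for all }y.
\]
This has two consequences. First, $0\leq\tau_t(a_t)\leq p_t$, so $\tau'_t(a_t)=\tau_t(a_t)$. Second, replacing $\tau_t$ by $\tau'_t$ in~\eqref{eq:rule} does not lower the minimum. So $a_t$ continues the run on $\sigma'$, and the extended cost of this step is $p_t$.

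Put $P=\sum_tp_t$. On $\sigma'$, the $h$th given path costs at most $K+\sum_{t\in E_h}p_t$ without skipping anything. Averaging over $h$ gives $\opt_s(\sigma')\leq K+P/(2\Gamma)$. Therefore
\[
P\leq\Gamma\opt_s(\sigma')\leq\Gamma K+\tfrac12P,
\]
that is, $P\leq2\Gamma K$. The path $a_0,\dots,a_T$ has the same cost on $\sigma$ as on $\sigma'$. By Lemma~\ref{lem:extended}, this cost is at most $3P\leq6\Gamma K$.
\end{proof}

\begin{lemma}\label{lem:noladder}
Let $k\geq1$, let $\Gamma$ be a bound for $k-1$ servers, and let $B=31k\Gamma$. Then every $B$-ladder for the $\ell$-local tasks on a product of $k$ finite spaces has length at most $(2k^2\ell\Gamma)^k$.
\end{lemma}
\begin{proof}
Put $H=2k\ell\Gamma$, and consider a $B$-ladder $(s_j,\sigma_j,r_j)_{j\in[n]}$. We write $d_i(x,y)$ for the distance between the $i$th coordinates of two states. For $I\subseteq[k]$, call a nonempty set $J\subseteq[n]$ \emph{$I$-narrow} if
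\[
d_i(s_h,s_{h'})\leq4r_{\max J}\quad\text{for all }h,h'\in J\text{ and }i\in I.
\]
We prove by downward induction on $|I|$ that every $I$-narrow set has at most $(kH)^{k-|I|}$ elements. Since $[n]$ is $\emptyset$-narrow, this proves the lemma.

Let $J$ be $I$-narrow, and put $j=\max J$ and $r=r_j$. Suppose first that $I=[k]$. If $J$ had an element $h<j$, then
\[
\opt_{s_j}(\sigma_j)\leq d(s_j,s_h)+\opt_{s_h}(\sigma_j)\leq(4k+1)r<Br,
\]
contrary to~\eqref{eq:ladder}. So $|J|=1$.

Now let $I\neq[k]$. Choose an inclusion-maximal set $Q\subseteq J\setminus\{j\}$ such that $d_i(s_h,s_{h'})>2r$ for all distinct $h,h'\in Q$ and all $i\notin I$.

\begin{claim}\label{clm:petals}
$|Q|\leq H-1$.
\end{claim}
\begin{proof}
Suppose otherwise, and fix $H$ elements of $Q$. Write $\sigma_j=(\tau_1,\dots,\tau_T)$. For each of these elements $h$, take a path $y^h$ for $\sigma_j$ from $s_h$ of cost at most $r$. Let $E_h$ be the set of times $t$ at which some coordinate of $y^h_t$ outside $I$ is a marked point of $\tau_t$.

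The path $y^h$ stays within distance $r$ of $s_h$. So in every coordinate outside $I$, the $H$ paths are at distinct points at all times. Each task has at most $\ell$ marked points in each coordinate. Hence every $t$ lies in at most $k\ell=H/(2\Gamma)$ of the sets $E_h$.

On the product of the spaces with indices in $I$, define
\[
\tau^I_t(u)=\max\{\tau_t(x):x_I=u\}.
\]
Applying~\eqref{eq:local} to states that agree outside $I$ shows that $\tau^I_t$ also satisfies~\eqref{eq:local}, with the same marked points in the coordinates of $I$. If $t\notin E_h$, then all marked coordinates of $y^h_t$ belong to $I$. In this case~\eqref{eq:local} shows that $y^h_t$ attains the maximum above, that is,
\[
\tau^I_t\bigl((y^h_t)_I\bigr)=\tau_t(y^h_t).
\]
Such an $h$ exists for every $t$, so $\tau^I_t$ is finite somewhere and is an $\ell$-local task.

Project the $H$ paths to the coordinates in $I$, and let them all start from $(s_j)_I$. As $J$ is $I$-narrow, the new starting point adds at most $4kr$ to the movement. So on $(\tau^I_1,\dots,\tau^I_T)$, the path with index $h$ has cost at most $(4k+1)r$ with the times in $E_h$ skipped. Since $|I|\leq k-1$, Lemma~\ref{lem:merge} gives a path from $(s_j)_I$ that skips nothing and costs at most $6\Gamma(4k+1)r$.

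Extend this path by keeping the servers outside $I$ at their positions in $s_j$. Since $\tau_t(x)\leq\tau^I_t(x_I)$ for all $x$, we obtain
\[
\opt_{s_j}(\sigma_j)\leq6\Gamma(4k+1)r\leq30k\Gamma r<Br.
\]
This contradicts~\eqref{eq:ladder}.
\end{proof}

For $q\in Q$ and $i\notin I$, let $J_{q,i}=\{h\in J\setminus\{j\}:d_i(s_h,s_q)\leq2r\}$. By the maximality of $Q$, these sets cover $J\setminus\{j\}$. Any two states indexed by $J_{q,i}$ are within $4r$ of each other in every coordinate of $I\cup\{i\}$. The scales are nonincreasing, so $r\leq r_{\max J_{q,i}}$. Thus $J_{q,i}$ is $(I\cup\{i\})$-narrow. By induction and Claim~\ref{clm:petals},
\[
|J|\leq1+(H-1)k\,(kH)^{k-|I|-1}\leq(kH)^{k-|I|}.\qedhere
\]
\end{proof}

Define $\Gamma_0=1$ and, for $k\geq1$,
\[
N_k=(2k^2\ell\,\Gamma_{k-1})^k+1,\qquad\Gamma_k=(744k\,\Gamma_{k-1})^{N_k}.
\]
The sequence $\Gamma_k$ is increasing. By induction on $k$, Lemma~\ref{lem:noladder} and inequality~\eqref{eq:total} show that $\Gamma_k$ is a bound for $k$ servers. By Lemma~\ref{lem:extended} and Observation~\ref{obs:finite}, $\WFA$ is strictly $3\Gamma_k$-competitive for $\ell$-local tasks on every product of $k$ metric spaces.

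It remains to estimate $\Gamma_k$. Put $u_k=14(k+1)\log\Gamma_k$. From $\Gamma_1=744^{2\ell+1}$ we get $u_1\leq840\ell$. For $k\geq2$, the number $\Gamma=\Gamma_{k-1}$ is at least $\max\{744,k,\ell\}$. Hence $N_k\leq\Gamma^{6k}$ and $\log(744k\Gamma)\leq3\log\Gamma\leq\Gamma$, so that $\log\Gamma_k\leq\Gamma^{7k}$. It follows that
\[
u_k\leq14(k+1)\Gamma^{7k}\leq\Gamma^{14k}=2^{u_{k-1}}.
\]
Therefore $3\Gamma_k\leq2^{u_k}\leq\tow_k(840\ell)$, which proves Theorem~\ref{thm:local}.

For Theorem~\ref{thm:main}, take all $k$ factors equal to the given metric space. A request $R$ corresponds to the task that is $0$ if some server is in $R$ and $\infty$ otherwise. This task is $\ell$-local with $R_1=\dots=R_k=R$, so Theorem~\ref{thm:local} applies.

\subsection{Proof of Theorem~\ref{thm:lower}}

All spaces in this subsection are finite ultrametric spaces. Each comes with a \emph{home}, which is a placement of its servers on distinct points. A \emph{round trip} for a request sequence is an offline solution that starts at home, serves the requests and returns home. To \emph{join} two spaces at distance $D$, where $D$ is at least both diameters, is to take their disjoint union and give every pair of points from different parts distance $D$. The result is again ultrametric.

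A \emph{$c$-trap} for $(k,\ell)$ consists of a space with $k$ servers, numbers $M>0$ and $T$, and an adaptive strategy that issues at most $T$ requests of size at most $\ell$. However the requests are answered, starting from home, we require that
\begin{enumerate}
\item the answers cost at least $M$ in total, and
\item the resulting sequence has a round trip of cost at most $M/c$.
\end{enumerate}
If a play is interrupted, the requests issued so far still have a round trip of cost at most $M/c$. Indeed, we can complete the play arbitrarily and shortcut the round trip for the full sequence. Let $\theta(k,\ell)$ be the supremum of all $c$ for which there is a $c$-trap for $(k,\ell)$.

\begin{lemma}\label{lem:trap}
If $c<\theta(k,\ell)$, then on some finite ultrametric space no deterministic algorithm is $c$-competitive for $(k,\ell)$-MSSMS.
\end{lemma}
\begin{proof}
Take a $c'$-trap with $c'>c$ and play it repeatedly. After each play, request an unoccupied home point for as long as there is one. These requests cost nothing offline, and each costs the algorithm at least the minimum distance of the space. If they continue forever, the algorithm is not competitive. Otherwise its servers return home, up to relabelling, and the next play starts. After $m$ plays, the algorithm has paid at least $mM$ and the optimum is at most $mM/c'$. Let $m$ tend to infinity.
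\end{proof}

The exponential lower bound for one server is due to Fiat et al.~\cite{FFK98}. We include a proof because we need it in terms of traps.

\begin{lemma}\label{lem:one}
$\theta(1,\ell)\geq2^{\ell-1}$ for all $\ell\geq1$.
\end{lemma}
\begin{proof}
Requesting a point away from home and then the home point gives $\theta(1,1)\geq1$. Now take a $c$-trap for $(1,\ell)$ with parameter $M$. Join two copies of its space at a distance $D\geq M$. Let $h_1$ and $h_2$ be their homes, and make $h_1$ the new home.

Play $m$ rounds. A round starts with the request $\{h_1,h_2\}$. If the answer is $h_i$, play the trap in copy $i$ with $h_{3-i}$ added to every request. End the round early if the server leaves copy $i$. All requests have size at most $\ell+1$, and the answers in each round cost at least $M$.

One of the copies is used in at most $m/2$ rounds. An offline server that stays in this copy pays at most $M/c$ in each of these rounds and nothing in the others. So there is a round trip of cost at most $mM/(2c)+2D$. Letting $m$ grow gives $\theta(1,\ell+1)\geq2c$.
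\end{proof}

A \emph{$(k',u,H)$-selector with error $\eta$} consists of a space of diameter at most $\eta$ with $k'$ servers, and a finite sequence of requests of size at most $u$, each having a colour in $[H]$. We require that
\begin{enumerate}
\item serving the whole sequence costs at least $1$ from every initial placement, and
\item for each colour, the sequence with the requests of that colour deleted has a round trip of cost at most $\eta$.
\end{enumerate}

\begin{lemma}\label{lem:selector}
For every $\eta>0$, there is a $(2,1,3)$-selector with error $\eta$. For every $\eta>0$ and $u\geq1$, there is a $(1,u,2^u)$-selector with error $\eta$.
\end{lemma}
\begin{proof}
Take $k'+1$ points at mutual distance $\eta/2$. Request them one at a time in cyclic order, for $\lceil2/\eta\rceil$ cycles, and colour each request by its point. With $k'$ servers, every cycle costs at least $\eta/2$. If one colour is deleted, the remaining points can be covered by moving at most one server, which later moves back. So this is a $(k',1,k'+1)$-selector with error $\eta$. The cases $k'=2$ and $k'=1$ give the first assertion and the case $u=1$ of the second.

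Let $u\geq2$, and let $m\geq3/\eta$ be an integer. By induction, there is a $(1,u-1,2^{u-1})$-selector with error $1/m$. Join two copies of it at distance $1$, and give them disjoint sets of colours. Let $h_1,h_2$ be their homes, and make $h_1$ the new home. Let $S_i$ be the request sequence of copy $i$ with $h_{3-i}$ added to every request. The new sequence consists of $m$ repetitions of $S_1S_2$.

Each repetition costs at least $1$. Indeed, if the server is in copy $i$ at all requests of $S_i$, then it serves the whole sequence of that copy. If this happens for neither $i$, then the server crosses between the copies during the repetition.

Suppose that a colour of copy $i$ is deleted. The server can go to $h_i$, make a round trip of cost at most $1/m$ in copy $i$ during each $S_i$, and wait at $h_i$ during each $S_{3-i}$. Including the travel from and to $h_1$, this costs at most $3$. Dividing all distances by $m$ gives the required selector.
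\end{proof}

\begin{lemma}\label{lem:simulate}
If $(k',u,H)$-selectors exist with arbitrarily small error, then $\theta(k+k',u+1)\geq\theta(k,H)$ for every $k\geq1$.
\end{lemma}
\begin{proof}
Take a $c$-trap for $(k,H)$ on a space $X$, with parameters $M$ and $T$. Take a selector with error $\eta$, multiply its distances by $M$, and call the resulting space $Y$. Join $X$ and $Y$ at a distance of at least $M$. The new home is the union of the two homes.

The new strategy simulates the trap. When the trap would request $\{x_1,\dots,x_H\}$, where points are repeated if necessary, we issue the whole selector sequence and add $x_a$ to each request of colour $a$. These requests have size at most $u+1$. We stop as soon as the answers have cost at least $M$ in total.

Suppose that a selector sequence is completed without stopping. Then no server has crossed between $X$ and $Y$, and the $k'$ servers in $Y$ have not served the whole sequence. So at some moment during the sequence, one of the $k$ servers in $X$ was on a point $x_a$. We give their positions at the first such moment to the simulated trap as its answer, and continue with its next request. By the triangle inequality, the simulated answers cost no more than the actual movement in $X$. Since a complete play of the trap costs at least $M$, we stop within $T$ selector sequences.

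Offline, the servers in $X$ follow a round trip of cost at most $M/c$ for the simulated requests. During each selector sequence, one of them stays on some $x_a$ and serves all requests of colour $a$. The servers in $Y$ serve the other requests by a round trip of cost at most $\eta M$. The total is at most $M/c+T\eta M$. Letting $\eta$ tend to zero gives $\theta(k+k',u+1)\geq c$.
\end{proof}

Let $\varphi(x)=2^{x-1}$. Lemmas~\ref{lem:selector} and~\ref{lem:simulate} give
\[
\theta(k+1,\ell)\geq\theta(k,\varphi(\ell))\quad\text{for }\ell\geq2,
\qquad\text{and}\qquad
\theta(k+2,2)\geq\theta(k,3).
\]
By the first inequality and Lemma~\ref{lem:one}, $\theta(k,\ell)$ is at least the $k$-fold iterate of $\varphi$ at $\ell$. For $x\geq1$ we have $\varphi(x+2)\geq2^x+2$. Hence $\theta(k,\ell)\geq\tow_k(\ell-2)+2$ for $\ell\geq3$. The second inequality then gives $\theta(k,2)\geq\tow_{k-2}(1)$ for $k\geq3$. Theorem~\ref{thm:lower} now follows from Lemma~\ref{lem:trap}.

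\begin{thebibliography}{MMS90}

\bibitem[BEK17]{BEK17}
N.~Bansal, M.~Eli\'a\v{s}, and G.~Koumoutsos.
Weighted $k$-server bounds via combinatorial dichotomies.
In \emph{Proceedings of FOCS}, 2017.

\bibitem[BLS92]{BLS92}
A.~Borodin, N.~Linial, and M.~Saks.
An optimal on-line algorithm for metrical task system.
\emph{Journal of the ACM}, 39(4), 1992.

\bibitem[Bur96]{Bur96}
W.~R. Burley.
Traversing layered graphs using the work function algorithm.
\emph{Journal of Algorithms}, 20(3), 1996.

\bibitem[CKZ26]{CKZ26}
C.~Coester, E.~Koutsoupias, and M.~Zbysi\'nski.
The $k$-server conjecture is true.
arXiv:2609.15979, 2026.

\bibitem[CL92]{CL92}
M.~Chrobak and L.~L. Larmore.
The server problem and on-line games.
In \emph{On-line Algorithms}, DIMACS Series in Discrete Mathematics and Theoretical Computer Science, vol.~7, 1992.

\bibitem[CV15]{CV15}
A.~Chiplunkar and S.~Vishwanathan.
Metrical service systems with multiple servers.
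\emph{Algorithmica}, 71(1), 2015.

\bibitem[ER60]{ER60}
P.~Erd\H{o}s and R.~Rado.
Intersection theorems for systems of sets.
\emph{Journal of the London Mathematical Society}, 35, 1960.

\bibitem[Feu98]{Feu98}
E.~Feuerstein.
Uniform service systems with $k$ servers.
In \emph{Proceedings of LATIN}, 1998.

\bibitem[FFK$^+$98]{FFK98}
A.~Fiat, D.~P. Foster, H.~Karloff, Y.~Rabani, Y.~Ravid, and S.~Vishwanathan.
Competitive algorithms for layered graph traversal.
\emph{SIAM Journal on Computing}, 28(2), 1998.

\bibitem[FR94]{FR94}
A.~Fiat and M.~Ricklin.
Competitive algorithms for the weighted server problem.
\emph{Theoretical Computer Science}, 130(1), 1994.

\bibitem[FRR94]{FRR94}
A.~Fiat, Y.~Rabani, and Y.~Ravid.
Competitive $k$-server algorithms.
\emph{Journal of Computer and System Sciences}, 48(3), 1994.

\bibitem[KP95]{KP95}
E.~Koutsoupias and C.~H. Papadimitriou.
On the $k$-server conjecture.
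\emph{Journal of the ACM}, 42(5), 1995.

\bibitem[KT04]{KT04}
E.~Koutsoupias and D.~S. Taylor.
The CNN problem and other $k$-server variants.
\emph{Theoretical Computer Science}, 324(2--3), 2004.

\bibitem[MMS90]{MMS90}
M.~S. Manasse, L.~A. McGeoch, and D.~D. Sleator.
Competitive algorithms for server problems.
\emph{Journal of Algorithms}, 11(2), 1990.

\bibitem[Sit14]{Sit14}
R.~Sitters.
The generalized work function algorithm is competitive for the generalized 2-server problem.
\emph{SIAM Journal on Computing}, 43(1), 2014.

\bibitem[SS06]{SS06}
R.~Sitters and L.~Stougie.
The generalized two-server problem.
\emph{Journal of the ACM}, 53(3), 2006.

\end{thebibliography}
\end{document}
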